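\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand\Rr{{\mathbb R}}
\newcommand\Zz{{\mathbb Z}}
\newcommand\Jcal{{\cal J}}
\newcommand\Kcal{{\cal K}}
\newcommand\Acal{{\cal A}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{The sharp Weyl remainder for almost every integrable system with
a curved energy surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the number of EBK levels below a fixed energy for an
integrable system with $n\ge2$ freedoms whose energy surface in action
space has nonvanishing curvature. We show that for almost every such
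system, smooth or analytic, this number differs from its Weyl term by
$O(\hbar^{-(n-1)/2-\eps})$ as $\hbar\to0$. No average is taken, and the
exponent is best possible. In particular, the bound conjectured by Hardy
for the Gauss circle problem holds for almost every smooth convex domain,
and its analogue holds in every dimension. For finite-dimensional families
we obtain explicit exponents which tend to the sharp one. In two freedoms
the energy surface may end on elliptic singularities, and we deduce the
bound $O(\hbar^{-1/2-\eps})$ for generic separable Schr\"odinger
operators. For the Laplacian on almost every simple surface of revolution
with twist we obtain the remainder $O(\lambda^{5/9+\eps})$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The semiclassical spectrum of an integrable system is the image of a
lattice. If $H(I)$ is the Hamiltonian in action variables, the EBK rule
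\cite{keller} places a level at each value $H(I_m)$, where
\begin{equation}\label{eq:EBK}
  I_m=\hbar(m+\mu/4),\qquad m\in\Zz^n .
\end{equation}
The vector $\mu$ of Maslov indices fixes the position of the lattice
relative to the singularities of the system. Foxman and Robbins \cite{FR}
expressed each index as a signed count of nondegenerate singularities; a
cycle which shrinks onto an elliptic singularity, oriented by its positive
action, has index $2$.

With the lattice in place, the first question about the spectrum is how
accurately phase-space volume counts the levels. Let $N(\hbar)$ be the
number of levels not exceeding $E$, and let $\Omega=\{H\le E\}$. The trace
formula of Berry and Tabor \cite{BT} writes the fluctuating part of $N$ as
a sum over periodic tori. When $\partial\Omega$ has nonvanishing curvature
each term is of order $\hbar^{-(n-1)/2}$, and semiclassical theory takes
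this to be the size of the whole sum \cite{berry}. The sum is far from
absolutely convergent, however. The problem is to decide whether
\begin{equation}\label{eq:goal}
  N(\hbar)=\hbar^{-n}\vol\Omega+O(\hbar^{-(n-1)/2-\eps})
  \quad\text{for every }\eps>0 .
\end{equation}

For convex $\Omega$ this is the classical lattice point problem, surveyed
in \cite{IKKN}. Hlawka \cite{hlawka} showed that no smooth body of
positive curvature has a remainder exponent below $(n-1)/2$. For the disk,
\eqref{eq:goal} is Hardy's conjecture \cite{hardy}. Huxley \cite{huxley}
obtained the exponent $131/208$ for general planar domains, and Li and
Yang \cite{LY} obtained $0.6289\ldots$ for the disk. For $n\ge4$,
\eqref{eq:goal} fails for the ball and can only be expected generically.
The metric theorems of Jarn\'{\i}k \cite{jarnik} and Schmidt
\cite{schmidt} give the exponent $n/2$. The expected exponent has been
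reached in mean square, for instance by Kendall \cite{kendall}, who
averages over translations, and by Petridis and Toth \cite{PT}, who
average over metrics. For surfaces of revolution, Colin de Verdi\`ere
\cite{CdV} proved that the generic Weyl remainder is $O(\lambda^{2/3})$,
and Bleher \cite{bleher} showed that under a twist condition it is of
order $\lambda^{1/2}$ in mean square. Sinai \cite{sinai} and Major
\cite{major} introduced infinite-dimensional ensembles of curves, of low
regularity, in order to study level spacings. To our knowledge
\eqref{eq:goal} has not been proved for any smooth body of positive
curvature, in any dimension $n\ge2$.

In this paper we prove that \eqref{eq:goal} holds for almost every such
body. The main point is that a single system has to satisfy the bound for
all $\hbar$ at once. The systems which are exceptional for one value of
$\hbar$ must therefore be much rarer than a mean-square estimate can
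show. We obtain this from a multilinear estimate. The reduction to the
multilinear case is the broad--narrow argument of Bourgain and Guth
\cite{BG}. The counting problem to which it leads is a relative of the
first spacing problem of Iwaniec and Mozzochi \cite{IM}, and we treat it
by elimination among well-separated variables, in the spirit of
Vinogradov's method.

We use the following conventions. We write $e(x)=e^{2\pi ix}$,
$x_+=\max(x,0)$ and $R=1/\hbar$. The letters $T$ and $M$ denote powers of
$2$, and $T\le R\le2T$. The relation $A\ll B$ means $A=O(B)$.

Systems depend on a parameter $a$ in an open subset $\Acal$ of a separable
Banach space $X$, which may be finite-dimensional. Fix any sequence
$e_1,e_2,\ldots$ with dense span in $X$. A set is {\it null} if it is
covered by countably many Borel sets, each of which, for some $l$, meets
every translate of $\Span\{e_1,\ldots,e_l\}$ in Lebesgue measure zero.
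``Almost every'' refers to this notion. By Fubini's theorem, a null set
has probability zero for every convergent random series
$a_0+\sum\xi_je_j$ whose coefficients are independent and have densities.
Since the $e_j$ are arbitrary, our results hold almost surely for every
nondegenerate Gaussian measure on $X$. We call $X$ a {\it dense space of
smooth functions} if it is continuously and densely included in
$C^\infty$. Such a space may consist entirely of analytic functions.

A smooth family of functions $g(a,y)$ is {\it $k$-ample} at $(a,y)$ if
every $(2k-1)$-jet at $y$ is the jet of a variation
$\partial_bg(a,\cdot)$, $b\in X$. This condition is open. It is unaffected
by a change of the coordinates $y$, or by multiplying all the variations
by a nonvanishing function. Finally, let
\begin{equation}\label{eq:beta}
  \beta_k=\frac{n-1}{2(nk-1)},\qquad k\ge2 .
\end{equation}

In Section~\ref{sec:count} we count near-coincidences between moments of
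lattice points. In Section~\ref{sec:sums} we deduce an almost sure bound
for sums over periodic tori. Section~\ref{sec:main} contains the main
result, Theorem~\ref{thm:main}: in a $k$-ample family the remainder
exponent is almost surely at most $(n-1)/2+\beta_k+\eps$. In
Section~\ref{sec:elliptic} we allow elliptic singularities in two
freedoms. Section~\ref{sec:examples} treats convex bodies, commuting
operators and separable potentials, and Section~\ref{sec:rot} treats
surfaces of revolution.

\section{Near-coincidences of moments}\label{sec:count}

We show first that a large sum over a cone of lattice points is large on
several well-separated subcones of a common size. We then bound the number
of ways in which two sets of points from these subcones can have nearly
the same moments. The number of subcones used is adjusted to their size in
Proposition~\ref{prop:choice}.

Fix $k\ge2$ and a half-open cube $Q\subset\Rr^{n-1}$ of side at most $1$.
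A {\it frequency} is a point $m=(p,q)\in\Zz^{n-1}\times\Zz$ with
$M\le q<2M$ whose {\it slope} $t=p/q$ lies in $Q$. We treat two cases
together; the second is needed only for Section~\ref{sec:rot}.
\begin{itemize}
\item {\it Regular case:} $Y(t)=t$ and $\theta_*=M^{-1/2}$.
\item {\it Symmetric case:} $n=2$, $Q=[0,\theta_0)$, $Y(t)=t^2$ and
$\theta_*=M^{-3/8}$.
\end{itemize}
Let $\Lambda_0=M^n\theta_*^{n-1}$, which equals $M^{(n+1)/2}$ and
$M^{13/8}$ respectively.

Given an integer $K\ge2$, form a tree of cubes with root $Q$ by dividing
each cube of side at least $\theta_*$ into $K^{n-1}$ equal children. A
terminal cube contains the slopes of $O(\Lambda_0)$ frequencies. For a
nonterminal cube $\sigma$ of side $\theta$, let $\rho=1$ in the regular
case, and let $\rho$ be the right endpoint of $\sigma$ in the symmetric
case. Put
\begin{equation}\label{eq:omega}
  \vartheta=\rho\theta,\qquad \omega(\sigma)=\theta^{n-1}/\rho,
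  \qquad\text{so that}\quad \sum_\sigma\omega(\sigma)\ll(\log2M)^2 .
\end{equation}
Implied constants in this section depend only on $n$, $k$, $K$ and $Q$.

\begin{defn}
Children $\sigma_1,\ldots,\sigma_k$ of a cube of side $\theta$ form a
spread family if there is a unit vector $v$ such that
$v\cdot(t-t')\ge\theta/K$ whenever $t\in\sigma_i$, $t'\in\sigma_j$ and
$i>j$. For $n=2$ we take $v=1$.
\end{defn}

\begin{prop}\label{prop:broad}
Attach to each frequency a complex number of modulus at most $1$, and let
$S_\sigma$ be the sum of these numbers over the frequencies with slope in
$\sigma$. There is a constant $C_0=C_0(n,k)\ge2$ such that every cube of
the tree satisfies
\begin{equation}\label{eq:broad}
  |S_\sigma|\ll M^{\log C_0/\log K}(\Lambda_0+S^*),\qquad
  S^*=\max\,\min_{1\le i\le k}|S_{\sigma_i}|,
\end{equation}
the maximum being taken over all spread families in the tree.
\end{prop}

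\begin{proof}
Given at most $k^2$ nonzero vectors $w$, some unit vector $v$ satisfies
$|v\cdot w|\ge c|w|$ for all of them, with $c=c(n,k)>0$. This is because
the proportion of unit vectors violating one such inequality tends to zero
with $c$. So any $k$ children whose centres are at mutual distance at
least $(1+\sqrt n)\theta/(cK)$ can be ordered to form a spread family. It
follows that there is a $C_0$, independent of $K$, such that any $C_0+1$
children of a cube contain a spread family.

Apply this to the $C_0+1$ children $\sigma'$ with the largest values of
$|S_{\sigma'}|$. We see that all but $C_0$ children have
$|S_{\sigma'}|\le S^*$, so that
\[
  |S_\sigma|\le C_0\max_{\sigma'}|S_{\sigma'}|+K^{n-1}S^* .
\]
The tree has depth at most $1+\log M/\log K$, and iteration gives
\eqref{eq:broad}.
\end{proof}

Now fix a spread family of children of $\sigma$. Let $R_0\ge1$, with
$R_0\ge M$ in the symmetric case. For $2\le d\le k$, let $\Jcal_d$ be the
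number of choices of frequencies $m_i,m_i'$ with slopes
$t_i,t_i'\in\sigma_i$, $1\le i\le d$, such that
\begin{equation}\label{eq:moments}
  \Big|\sum_{i=1}^d\big(q_iY(t_i)^\alpha-q_i'Y(t_i')^\alpha\big)\Big|
  \le\frac1{R_0}
\end{equation}
for all multi-indices $\alpha$ with $|\alpha|\le2k-1$.

\begin{prop}\label{prop:count}
\[
  \Jcal_d\ll(M^n\theta^{n-1})^d\prod_{i=1}^{d-1}
  \min\Big(M,\,1+\frac1{R_0\vartheta^{2i+1}}\Big)
  \Big(1+\frac{\theta}{R_0\vartheta^{2i}}\Big)^{n-1}.
\]
\end{prop}

\begin{proof}
Fix $t_\sigma\in\sigma$ and use the coordinate
$y=(Y(t)-Y(t_\sigma))/\vartheta$, which is bounded on $\sigma$. There is a
constant $c>0$ such that
\begin{align}
  v\cdot(y-y')&\ge c &&(t\in\sigma_i,\ t'\in\sigma_j,\ i>j),
  \label{eq:sep}\\
  |t-t'|&\ll\theta|y-y'| &&(t,t'\in\sigma_i,\ i\ge2).\label{eq:lip}
\end{align}
In the regular case this is immediate. In the symmetric case it follows
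because $t\ge\max(\theta/K,\rho-\theta)\ge\rho/(2K)$ on $\sigma_i$ for
$i\ge2$.

As $\theta\ge1/M$, there are $O((M^n\theta^{n-1})^d)$ choices of
$m_1,\ldots,m_d$. Fix one, and choose $m_d',m_{d-1}',\ldots,m_1'$ in that
order. To count the possible values of $m_r'$, consider two solutions
$(m_i')$ and $(m_i'')$ of \eqref{eq:moments} which agree for $i>r$. A
polynomial $P(y)$ of degree $j\le2k-1$ with bounded coefficients has
coefficients $O(\vartheta^{-j})$ when written in terms of $Y$. Hence
\begin{equation}\label{eq:test}
  \sum_{i=1}^r\big(q_i'P(y_i')-q_i''P(y_i'')\big)\ll\frac1{R_0\vartheta^j}.
\end{equation}

For $r=1$, the choice $P=1$ gives $q_1'-q_1''\ll1$. Suppose that
$q_1'=q_1''$. The moments with $|\alpha|=1$ give $p_1'-p_1''\ll1$ in the
regular case. In the symmetric case they give
$(p_1')^2-(p_1'')^2\ll M/R_0\le1$, with $p_1',p_1''\ge0$. So there are
$O(1)$ choices of $m_1'$.

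For $r\ge2$ we eliminate the first $r-1$ points. Let $w=y_r'-y_r''$. If
$w\ne0$, put $v'=v\pm c_1w/|w|$, the sign being that of $v\cdot w$;
otherwise put $v'=v$. Then $|v'\cdot w|\ge c_1|w|$. We take the constant
$c_1>0$ so small that \eqref{eq:sep} holds with $v'$ and $c/2$ in place of
$v$ and $c$. Let
\[
  P(y)=\prod_{i<r}\big(v'\cdot(y-y_i')\big)\big(v'\cdot(y-y_i'')\big).
\]
This is a monic polynomial of degree $2r-2$ in $v'\cdot y$, whose roots
lie at least $c/2$ to the left of both $v'\cdot y_r'$ and
$v'\cdot y_r''$. Therefore
\begin{equation}\label{eq:mono}
  P(y_r')\gg1,\qquad P(y_r'')\gg1,\qquad
  |w|\ll|P(y_r')-P(y_r'')|\ll|w| .
\end{equation}
When \eqref{eq:test} is applied to $P(y)\,v'\cdot(y-y_r'')$, only one term
survives, and we get $M|w|\ll R_0^{-1}\vartheta^{1-2r}$. Applied to $P$,
it gives
\begin{equation}\label{eq:last}
  (q_r'-q_r'')P(y_r'')+q_r'\big(P(y_r')-P(y_r'')\big)
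  \ll R_0^{-1}\vartheta^{2-2r}.
\end{equation}
Together these imply that $q_r'-q_r''\ll R_0^{-1}\vartheta^{1-2r}$. If
$q_r'=q_r''$, then \eqref{eq:lip}, \eqref{eq:mono} and \eqref{eq:last}
give
\[
  |p_r'-p_r''|\ll M\theta|w|\ll\theta R_0^{-1}\vartheta^{2-2r}.
\]
Thus the number of choices of $m_r'$ is bounded by a constant times the
factor with $i=r-1$ in the statement.
\end{proof}

\begin{prop}\label{prop:choice}
For each spread family of children of $\sigma$, either
\begin{equation}\label{eq:diag}
  \Jcal_k\ll\omega(\sigma)M^{nk},
\end{equation}
or there is a $d$ with $2\le d\le k$ such that
\begin{equation}\label{eq:offdiag}
  \Jcal_d\ll\omega(\sigma)\,\frac{\Lambda_0^{2d}}{MR_0}.
\end{equation}
\end{prop}

\begin{proof}
We may assume that $M\ge2$. Write $R_0=M^\kappa$, $\theta=M^{-\tau}$,
$\vartheta=M^{-\lambda}$ and $D=d-1$. Proposition~\ref{prop:count} gives
$\Jcal_d\ll\omega(\sigma)M^{nd+\Xi}$, where
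\[
  \Xi=\sum_{i=1}^D\big(x_i+(n-1)z_i\big)-(n-1)D\tau-(\lambda-\tau),
\]
\[
  x_i=\min\big(1,((2i+1)\lambda-\kappa)_+\big),\qquad
  z_i=(2i\lambda-\tau-\kappa)_+ .
\]
If $\kappa\ge(2k-1)\lambda$, take $d=k$. All the $x_i$ and $z_i$ vanish,
and \eqref{eq:diag} holds.

Otherwise we prove \eqref{eq:offdiag}. In the regular case we have
$\lambda=\tau\le1/2$, and we need $\Xi\le D-\kappa$. In the symmetric case
we have $\tau\le\lambda\le2\tau\le3/4$ and $\kappa\ge1$, and we need
$\Xi\le(5D+1)/4-\kappa$.

If $\kappa<\lambda$ we are in the regular case, and $D=1$ gives
\[
  \Xi\le1+(n-1)(\tau-\kappa)-(n-1)\tau\le1-\kappa .
\]
In the remaining case choose $1\le D\le k-1$ with
$(2D-1)\lambda\le\kappa<(2D+1)\lambda$, and let
$s=(2D+1)\lambda-\kappa\le2\lambda$. Then $x_i=z_i=0$ for $i<D$, while
$x_D=\min(1,s)$ and $z_D=(s-\lambda-\tau)_+$. In the regular case $z_D=0$,
so that
\[
  \Xi\le s-D\tau=(D+1)\tau-\kappa\le D-\kappa .
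\]
In the symmetric case $x_D+z_D\le s+(1-\lambda-\tau)_+$, so that
\[
  \Xi+\kappa\le\max(2\lambda,\,1+\lambda-\tau)+(D-1)(2\lambda-\tau)
  \le\frac32+\frac98(D-1)\le\frac{5D+1}4 .\qedhere
\]
\end{proof}

\section{Sums over periodic tori}\label{sec:sums}

We now bound the sums which occur in the trace formula. Ampleness implies
that averaging over $a$ removes all terms except the solutions of
\eqref{eq:moments}. Taking a supremum over $T\le R\le2T$ costs a factor
$TM$, which is offset by the denominator in \eqref{eq:offdiag}.

Let $G(a,Y,z)$ be real and smooth near $(a_0,Y(t_0),0)$, where $z\in\Rr^2$
is an auxiliary parameter, and $t_0=0$ in the symmetric case. Given a ball
$B$ about $a_0$ and a cube $Q$, we consider the sums
\begin{equation}\label{eq:S}
  S=\sum_{\substack{M\le q<2M\\ t=p/q\,\in\,Q}}
  \gamma_{m,T}\,c(a,t,z)\,e\big(RqG(a,Y(t),z)\big),\qquad z=(1/R,u_T).
\end{equation}
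Here $c$ is smooth near $B\times\overline Q\times\{0\}$, the coefficients
$\gamma_{m,T}$ are bounded, and $u_T\to0$. Neither $\gamma_{m,T}$ nor
$u_T$ depends on $a$ or $R$. In the regular case we allow $M\le T^n$. In
the symmetric case we take $k=5$ and allow $M\le T^{4/9}$.

\begin{prop}\label{prop:sums}
Suppose that $G(\cdot,\cdot,0)$ is $k$-ample at $(a_0,Y(t_0))$. Then $B$
and $Q$ can be chosen, with $Q$ centred at $t_0$ in the regular case, so
that the following holds for any $c$, $\gamma_{m,T}$ and $u_T$ as above.
For almost every $a\in B$ and every $\eps>0$,
\begin{equation}\label{eq:Sbound}
  S\ll M^{(n+1)/2}\,T^{\beta_k+\eps}\qquad(T\to\infty),
\end{equation}
uniformly in $M$ and in $R\in[T,2T]$. The ball $B$ may be shrunk at will.
If $n=2$, the bound also holds uniformly when $t$ is restricted to an
arbitrary subinterval of $Q$.
\end{prop}

\begin{proof}
We first choose $B$ and $Q$. To treat colliding slopes uniformly we use
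Kergin interpolation, as is done for Gaussian fields in \cite{GS}. Given
nodes $Y_0,\ldots,Y_{2k-1}$, not necessarily distinct, in the convex set
$Y(\overline Q)$, let
\[
  \Pi f(Y)=\sum_{j=0}^{2k-1}\int_{\Delta_j}
  D^jf\Big(\sum_{i=0}^j s_iY_i\Big)(Y-Y_0,\ldots,Y-Y_{j-1})\,ds,
\]
where $\Delta_j$ is the standard simplex, with total mass $1/j!$. This
polynomial has degree at most $2k-1$ and agrees with $f$ at every node
\cite{MM}. The formula shows that its coefficients are
$O(\|f\|_{C^{2k-1}})$, that it is continuous in the nodes, and that it is
the Taylor polynomial of $f$ when the nodes coincide.

For each $|\alpha|\le2k-1$, ampleness provides a vector $b_\alpha$ such
that $\partial_{b_\alpha}G(a_0,\cdot,0)$ has the same $(2k-1)$-jet as
$Y^\alpha$ at $Y(t_0)$. The jets form a finite-dimensional space, so we
can take all the $b_\alpha$ in some $V=\Span\{e_1,\ldots,e_l\}$. Choose
$B$ and $Q$ so small that the absolute values of the coefficients of
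\begin{equation}\label{eq:close}
  \Pi\,\partial_{b_\alpha}G(a,\cdot,z)-Y^\alpha
\end{equation}
have sum at most $1/2$, for all $\alpha$, all $a\in B$, all small $z$ and
all choices of nodes.

Next we compute a mean value. Fix a translate of $V$, with Lebesgue
measure $da$, and a smooth function $W\ge0$ on it with compact support in
$B$. Fix a small $\eps>0$, choose $K$ with $\log C_0/\log K\le\eps/n$, and
let $R_0=T^{1-\eps}$. Let $S_\sigma$ be the part of \eqref{eq:S} with
$t\in\sigma$. We claim that for every spread family, every $2\le d\le k$
and every $L$,
\begin{equation}\label{eq:mean}
  \int\prod_{i=1}^d|S_{\sigma_i}|^2\,W\,da\ll\Jcal_d+T^{-L}.
\end{equation}
Expand the product. The term indexed by $(m_i,m_i')$ has phase
$R\Theta(a)$, where
\[
  \Theta(a)=\nu\big(G(a,\cdot,z)\big),\qquad
  \nu=\sum_{i=1}^d\big(q_i\delta_{Y(t_i)}-q_i'\delta_{Y(t_i')}\big).
\]
Let $\|\nu\|=\max_{|\alpha|\le2k-1}|\nu(Y^\alpha)|$. Take the atoms of
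$\nu$ as nodes, repeating them if necessary, so that $\nu(f)=\nu(\Pi f)$
for all $f$. Then every derivative of $\Theta$ along $V$ is $O(\|\nu\|)$
on the support of $W$. If $\alpha$ attains the maximum in $\|\nu\|$, our
condition on \eqref{eq:close} gives
$|\partial_{b_\alpha}\Theta|\ge\|\nu\|/2$ throughout $B$. Integrating by
parts $j$ times along $b_\alpha$, we find that the term is
$O((R\|\nu\|)^{-j})$. There are $O(T^{2n^2k})$ terms in all, so those with
$\|\nu\|>1/R_0$ contribute $O(T^{-L})$ when $j$ is large. The other terms
are bounded and number $\Jcal_d$. This proves \eqref{eq:mean}.

To take the supremum over $R$, let $P=\prod_{i\le d}|S_{\sigma_i}|^2$ and
use the Sobolev--Gallagher inequality
\[
  \sup_{T\le R\le2T}P\le\int_T^{2T}\big(T^{-1}P+|\partial_RP|\big)\,dR .
\]
The sum $\tilde S_\sigma=M^{-1}\partial_RS_\sigma$ has the same phases as
$S_\sigma$, and its amplitudes are bounded together with all their
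derivatives along $V$. So \eqref{eq:mean} remains true when one
$S_{\sigma_i}$ is replaced by $\tilde S_{\sigma_i}$. Since
\[
  |\partial_RP|\le M\sum_{i=1}^d\Big(P+|\tilde S_{\sigma_i}|^2
  \prod_{j\ne i}|S_{\sigma_j}|^2\Big),
\]
we obtain
\begin{equation}\label{eq:sup}
  \int\sup_{T\le R\le2T}\ \min_{1\le i\le k}|S_{\sigma_i}|^{2d}\;W\,da
  \ll TM(\Jcal_d+T^{-L}).
\end{equation}

If $M\le T^{1/(nk-1)}$, then \eqref{eq:Sbound} follows from the trivial
bound $S\ll M^n$. So assume that $M>T^{1/(nk-1)}$, and let
\[
  \Lambda=M^{(n+1)/2}T^{\beta_k+\eps}.
\]
We have $\Lambda\ge T^\eps\Lambda_0$; in the symmetric case this holds
because $M^{1/8}\le T^{1/18}=T^{\beta_5}$. For a given spread family of
children of $\sigma$, consider the open set of $a$ such that
$\min_i|S_{\sigma_i}|>\Lambda$ for some $R\in[T,2T]$. We bound its
$W\,da$-measure by \eqref{eq:sup} and Chebyshev's inequality, with $L$ so
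large that $T^{-L}$ is negligible. If \eqref{eq:offdiag} holds, the
measure is
\[
  \ll\omega(\sigma)\,\frac T{R_0}\Big(\frac{\Lambda_0}\Lambda\Big)^{2d}
  \le\omega(\sigma)T^{-\eps}.
\]
If \eqref{eq:diag} holds, then since $1-2k\beta_k=(k-1)/(nk-1)$, it is
\[
  \ll\omega(\sigma)\,TM^{nk+1}\Lambda^{-2k}
  =\omega(\sigma)\,T^{1-2k\beta_k-2k\eps}M^{1-k}
  \le\omega(\sigma)T^{-\eps}.
\]
Each cube has $O(1)$ spread families of children. By \eqref{eq:omega}, the
total over all families and all $M$ is $O(T^{-\eps}\log^3T)$, which is
summable over the powers of $2$.

By the Borel--Cantelli lemma, the Borel set of $a\in B$ which lie in one
of these open sets for infinitely many $T$ has $W\,da$-measure zero. As
$W$ and the translate of $V$ are arbitrary, this set is null. Outside it,
Proposition~\ref{prop:broad} gives $S_\sigma\ll T^\eps\Lambda$ for all
large $T$, all $R$ and $M$, and all cubes of the tree. Letting $\eps$ run
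through a sequence tending to zero, we get \eqref{eq:Sbound}. For the last
assertion, note that an interval is a disjoint union of $O(\log2M)$
intervals of the tree and at most two pieces of terminal intervals.
\end{proof}

\section{The counting function}\label{sec:main}

In this section we count the levels carried by a compact set of regular
tori. We let the Hamiltonian depend on $\hbar$, since for $n>3$ the higher
corrections to the EBK rule contribute more than the remainder we are
aiming for.

Let $U\subset\Rr^n$ be open, and let $H(a,I,\hbar)$ be real and smooth on
$\Acal\times U\times(-1,1)$. Let $\phi(I,\hbar)\ge0$ be a smooth weight
which vanishes for $I$ outside a compact set $\Kcal\subset U$. Fix
$E\in\Rr$ and $\mu\in\Rr^n$, and let
$\Sigma_a=\{I\,|\,H(a,I,0)=E\}$ denote the energy surface. For
$I_m\in\Kcal$, let $E_m$ be any real numbers such that
\begin{equation}\label{eq:levels}
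  E_m=H(a,I_m,\hbar)+O(\hbar^{(n+1)/2})
\end{equation}
uniformly in $m$.

\begin{thm}\label{thm:main}
Suppose that for each $a\in\Acal$ the following conditions hold at every
point of $\Sigma_a\cap\Kcal$: i) $d_IH\ne0$; ii) the Gauss curvature of
$\Sigma_a$ is nonzero; iii) the restrictions to $\Sigma_a$ of the
variations $\partial_bH(a,\cdot,0)$ realise all $(2k-1)$-jets. Then for
almost every $a\in\Acal$ and every $\eps>0$, as $\hbar\to0$,
\begin{equation}\label{eq:main}
  \sum_{E_m\le E}\phi(I_m,\hbar)
  =\hbar^{-n}\int_{H(a,I,\hbar)\le E}\phi(I,\hbar)\,dI
  +O\big(\hbar^{-(n-1)/2-\beta_k-\eps}\big).
\end{equation}
If iii) holds for every $k$, the remainder is $O(\hbar^{-(n-1)/2-\eps})$.
\end{thm}

\begin{proof}
The last statement follows from the first, as $\beta_k\to0$. Since $X$ is
separable, it suffices to prove the first for almost every $a$ near a
given $a_0$.

We begin by smoothing. Let $F_u$ be the product of $\phi$ and the
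indicator function of $\{H\le E+u\}$. Let $\chi\ge0$ be a smooth even
function of integral $1$ supported in the unit ball, and put
\[
  \eta=T^{-(n-1)/2},\qquad\delta=\hbar\eta,\qquad
  \chi_\delta(I)=\delta^{-n}\chi(I/\delta),\qquad
  u_T^\pm=\pm T^{-(n+1)/2+\eps}.
\]
Both $\delta$ and the error in \eqref{eq:levels} are $o(|u_T^\pm|)$, and
$\phi$ varies by $O(\delta)$ on a ball of radius $\delta$. So, up to an
error $O(R^n\delta)=O(T^{(n-1)/2})$, the left-hand side of \eqref{eq:main}
lies between the values at $u=u_T^-$ and $u=u_T^+$ of
\begin{equation}\label{eq:poisson}
  \sum_m(F_u*\chi_\delta)(I_m)
  =R^n\sum_m e(-m\cdot\mu/4)\,\hat\chi(\eta m)
  \int F_u(I)\,e(Rm\cdot I)\,dI .
\end{equation}
Here we have used Poisson summation. The term $m=0$ differs from the main
term in \eqref{eq:main} by $O(R^n|u|)=O(T^{(n-1)/2+\eps})$. The terms with
$|m|>T^n$ are negligible because $\hat\chi$ decays rapidly.

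For the other terms we localise. Put $z=(\hbar,u)$, and consider a point
of $\Sigma_{a_0}\cap\Kcal$. After permuting the coordinates and changing
their signs, which preserves $\Zz^n$, we may write $\{H\le E+u\}$ near
this point as $\{I_n\le f(a,x,z)\}$, where $x=(I_1,\ldots,I_{n-1})$. By
ii), the equation $t=-\nabla_xf$ has a smooth local solution $x(a,t,z)$.
The Legendre transform
\begin{equation}\label{eq:legendre}
  G(a,t,z)=t\cdot x+f(a,x,z),\qquad x=x(a,t,z),
\end{equation}
satisfies $\partial_bG=\partial_bf=-\partial_bH/\partial_{I_n}H$ at
corresponding points. By iii) it is $k$-ample, so
Proposition~\ref{prop:sums} supplies a ball $B$ and a cube $Q$. Choose a
small neighbourhood of the point on which $-\nabla_xf$ stays in a compact
subset of the interior of $Q$, for all $(a,z)$ near $(a_0,0)$.

By a finite partition of unity, we may assume that $\phi$ is supported in
such a neighbourhood, or else away from $\Sigma_{a_0}$. In the latter case
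$F_u$ is smooth, and the terms with $m\ne0$ are negligible. In the former,
write $m=(p,q)$ and $I_n=f-s$. The integral in \eqref{eq:poisson} becomes
\[
  \int_0^\infty\!\!\int\phi\big((x,f-s),\hbar\big)\,
  e\big(R(p\cdot x+qf)\big)\,e(-Rqs)\,dx\,ds .
\]
If $q=0$ or $p/q\notin Q$, then $|p+q\nabla_xf|\gg|m|$ on the support, and
the integral decays faster than any power of $R|m|$. The terms with $q<0$
are the conjugates of those with $q>0$. For $q>0$ and $t=p/q\in Q$,
integration by parts in $s$ and stationary phase in $x$
\cite[Section~7.7]{hormander} give
\[
  e\big(RqG(a,t,z)\big)\sum_{j=0}^{n-1}c_j(a,t,z)(Rq)^{-(n+1)/2-j}
  +O\big((Rq)^{-(3n+1)/2}\big),
\]
with smooth coefficients $c_j$. The remainders contribute $O(1)$ to
\eqref{eq:poisson}. For each $j$, the terms with $M\le q<2M$ contribute
\[
  R^{(n-1)/2-j}M^{-(n+1)/2-j}\,S,
\]
where $S$ has the form \eqref{eq:S} with
$\gamma_{m,T}=e(-m\cdot\mu/4)\hat\chi(\eta m)(M/q)^{(n+1)/2+j}$. There are
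$O(\log T)$ values of $M\le T^n$. So by Proposition~\ref{prop:sums} the
total is $O(T^{(n-1)/2+\beta_k+\eps})$ for almost every $a$ near $a_0$. It
remains to let $\eps$ run through a sequence tending to zero.
\end{proof}

\section{Elliptic singularities in two freedoms}\label{sec:elliptic}

For a system on $\Rr^4$, the energy curve in action space may end on
elliptic singularities, at which one of the actions vanishes. We show that
no cutoff is needed there. The levels are counted column by column, which
leads to sums of the sawtooth function
$\psi(y)=y-\lfloor y\rfloor-\frac12$. Throughout this section $n=2$, so
that $\beta_k=1/(4k-2)$.

\begin{prop}\label{prop:saw}
Let $J$ be a compact interval, and let $f(a,x,u)$ be real and smooth near
$\{a_0\}\times J\times\{0\}$, with $f_{xx}\ne0$. Suppose that either
\begin{itemize}
\item[i)] $f(\cdot,\cdot,0)$ is $k$-ample at $(a_0,x)$ for all $x\in J$;
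or
\item[ii)] $k=5$, $J=[0,L]$ and $f=\Phi(a,x^2,u)$, where $\Phi$ is smooth
and $\Phi(\cdot,\cdot,0)$ is $5$-ample at $(a_0,v)$ for all $v\in[0,L^2]$.
\end{itemize}
Fix $s_1,s_2\in\Rr$ and a sequence $u_T\to0$. Then for almost every $a$
near $a_0$ and every $\eps>0$,
\[
  \sum_{j\in\Zz:\ \hbar(j+s_1)\in J'}
  \psi\big(Rf(a,\hbar(j+s_1),u_T)+s_2\big)\ll T^{1/2+\beta_k+\eps}.
\]
The bound is uniform in $R\in[T,2T]$ and in intervals $J'$ contained in a
fixed neighbourhood of $J$, with $J'\subset[0,\infty)$ in case ii).
\end{prop}

\begin{proof}
Let $q_0=\lfloor T^{1/2-\beta_k}\rfloor$. By Vaaler's theorem
\cite[Appendix]{GK}, $\psi$ lies between two real trigonometric
polynomials of degree $q_0$ whose constant terms are $O(1/q_0)$ and whose
$q$th coefficients are $O(1/|q|)$. The constant terms contribute
$O(T^{1/2+\beta_k})$. It remains to bound sums
\[
  \sum_{q=1}^{q_0}\frac{\gamma_q}{q}\,U_q,\qquad
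  U_q=\sum_{\hbar(j+s_1)\in J'}e\big(qRf(a,\hbar(j+s_1),u_T)\big),
\]
in which the $\gamma_q$ are bounded and independent of $a$, $R$ and $J'$.
Van der Corput's transformation \cite[Lemma~3.6]{GK} gives
\[
  U_q=e(\pm\tfrac18)\Big(\frac Rq\Big)^{1/2}
  \sum_{t=p/q\,\in\,-f_x(J')}\frac{e(RqG-ps_1)}{|f_{xx}|^{1/2}}
  +O\Big(\Big(\frac Rq\Big)^{1/2}+\log R\Big).
\]
Here $G$ is the Legendre transform \eqref{eq:legendre} at $t$, and
$f_{xx}$ is evaluated at $x(a,t,u_T)$. The error terms contribute
$O(T^{1/2})$.

In case i), $G$ is $k$-ample at each slope in the compact interval
$-f_x(a_0,J,0)$. Cover a neighbourhood of this interval by finitely many
of the intervals $Q$ supplied by Proposition~\ref{prop:sums}. The terms
with $M\le q<2M$ then form a bounded number of sums $R^{1/2}M^{-3/2}S$,
each over a subinterval of some $Q$. The result follows from
\eqref{eq:Sbound}.

In case ii) we may assume, changing the sign of $p$ if necessary, that the
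slopes are nonnegative. At nonzero slopes $G$ is $5$-ample as before. Near
$t=0$, put $v=x^2$. Then $t^2=4v\Phi_v^2$ and $G=\Phi-2v\Phi_v$. Since
$2\Phi_v=f_{xx}\ne0$ at $v=0$, the map $v\mapsto t^2$ is a local
diffeomorphism. So $G$ is a smooth function of $Y=t^2$, and as such it is
$5$-ample, because $\partial_bG=\partial_b\Phi$. As $q_0\le T^{4/9}$, the
symmetric case of Proposition~\ref{prop:sums} covers the slopes near zero.
\end{proof}

Now let $H(a,I)$ be smooth up to the boundary of the quadrant
$I_1,I_2\ge0$, with both frequencies $\partial H/\partial I_i$ positive.
Suppose that $\Sigma_a$ is an arc joining $(\ell_1,0)$ to $(0,\ell_2)$,
where $\ell_1,\ell_2>0$, and let $\Omega_a$ be the region below it. Let
$0\le\mu_1,\mu_2\le4$. Consider levels $E_m$, $m_1,m_2\ge0$, with
$E_m=H(a,I_m)+O(\hbar^2)$ uniformly whenever $E_m$ or $H(a,I_m)$ is at
most $E+1$. Let $N(\hbar)$ be the number of levels not exceeding $E$.

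\begin{thm}\label{thm:elliptic}
Suppose that for each $a\in\Acal$, conditions ii) and iii) of
Theorem~\ref{thm:main} hold on the closed arc $\Sigma_a$. Then for almost
every $a\in\Acal$ and every $\eps>0$,
\begin{equation}\label{eq:elliptic}
  N(\hbar)=\frac{\vol\Omega_a}{\hbar^2}
  +\frac{(2-\mu_1)\ell_2+(2-\mu_2)\ell_1}{4\hbar}
  +O\big(\hbar^{-1/2-\beta_k-\eps}\big).
\end{equation}
If iii) holds for every $k$, the remainder is $O(\hbar^{-1/2-\eps})$.
\end{thm}

\noindent For elliptic singularities the formula of \cite{FR} gives
$\mu_1=\mu_2=2$. The second term in \eqref{eq:elliptic} then vanishes, so
that the singularities leave no trace above the level of the fluctuations.

\begin{proof}
For large $T$, $N(\hbar)$ lies between the numbers $N_u$ of lattice points
in $\{H\le E+u\}$, for $u=\pm T^{-3/2}$. Write this region as
$0\le I_1\le\ell$, $0\le I_2\le f(a,I_1,u)$. We extend $H$, and hence $f$,
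smoothly across the axes by Seeley's linear extension operator
\cite{seeley}, which preserves smoothness in $a$. With
$x_j=\hbar(j+\mu_1/4)$,
\[
  N_u=\sum_{j\ge0,\ x_j\le\ell}
  \Big(Rf(x_j)+\frac12-\frac{\mu_2}4
  -\psi\Big(Rf(x_j)-\frac{\mu_2}4\Big)\Big).
\]
There are $R\ell+O(1)$ terms. As $f(\ell)=0$, the Euler--Maclaurin formula
gives
\[
  \sum_jRf(x_j)=R^2\int_0^\ell f\,dx
  +\Big(\frac12-\frac{\mu_1}4\Big)Rf(0)+O(1).
\]
Replacing $u$ by $0$ changes these main terms by $O(T^{1/2})$. The
sawtooth sum is bounded by case i) of Proposition~\ref{prop:saw}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Convex bodies.}
Let $X$ be a dense space of smooth functions on $S^{n-1}$, or of smooth
even functions on $S^{n-1}$. Let $\Acal$ be the open set of positive
$a\in X$ for which
\[
  \Omega_a=\{I\in\Rr^n\,|\ |I|\,a(I/|I|)\le1\}
\]
is a convex body of positive curvature.

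\begin{thm}\label{thm:convex}
Let $n\ge2$. For almost every $a\in\Acal$ and every $\eps>0$,
\[
  \#(\Zz^n\cap R\,\Omega_a)=R^n\vol\Omega_a+O\big(R^{(n-1)/2+\eps}\big)
  \qquad(R\to\infty).
\]
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:main} locally in $a$, with $\mu=0$, $E=1$ and
$\phi=1$ on a large ball. For $H$ take $|I|\,a(I/|I|)$, multiplied by a
cutoff which vanishes near the origin and equals $1$ outside a small
neighbourhood of it. On $\Sigma_a$ we have $\partial_bH=b/a$. Smooth
functions on the sphere, and smooth even functions, realise all jets at a
point. By density, so do the elements of $X$. Thus iii) holds for every
$k$.
\end{proof}

By Hlawka's theorem \cite{hlawka} the remainder is never
$o(R^{(n-1)/2})$, so the exponent cannot be improved.

For a finite-dimensional example, let $X$ be the space of real forms of
degree $2k$, $k\ge2$, and let $H(a,I)=a(I)$. In a projective chart the
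variations are all the polynomials of degree at most $2k$, multiplied by a
fixed nonvanishing function, so iii) holds. Hence, for almost every
positive form for which $\{a\le1\}$ has positive curvature, the lattice
remainder is $O(R^{(n-1)/2+\beta_k+\eps})$. The exponent is $3/5$ for
binary sextics and $6/5$ for ternary quartics. Putting $k=1$ in
\eqref{eq:beta} gives the exponent $n/2$ of Jarn\'{\i}k and Schmidt.

\subsection{Commuting operators.}
Let $\hat F=(\hat F_1,\ldots,\hat F_n)$ be a quantum integrable system on
$\Rr^n$, that is, commuting self-adjoint semiclassical pseudodifferential
operators with classical symbols, jointly elliptic at infinity, whose
joint principal symbol $F$ is proper. We use the Bohr--Sommerfeld theorem
\cite{charbonnel,DHV}. Near a regular value of $F$ with connected fibre,
the joint eigenvalues are simple and are given by
$\Gamma(I_m,\hbar)+O(\hbar^\infty)$. Here $\Gamma$ is smooth, and
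$\Gamma(\cdot,0)$ is the diffeomorphism which expresses $F$ in action
variables.

Let $\varphi\ge0$ be smooth and supported in such a neighbourhood, and let
$X$ be a dense space of smooth functions on $\Rr^n$. The family
$H(a,I,\hbar)=a(\Gamma(I,\hbar))$ satisfies iii) for every $k$. Conditions
i) and ii) amount to isoenergetic nondegeneracy of $a(F)$ on the tori of
energy $E$ over the support of $\varphi$. For almost every $a$ with this
open property, Theorem~\ref{thm:main} gives
\[
  \Tr\big(\varphi(\hat F)\,{\bf1}_{a(\hat F)\le E}\big)
  =\sum_{0\le j<(n+1)/2}A_j\hbar^{j-n}+O\big(\hbar^{-(n-1)/2-\eps}\big).
\]
The $A_j$ are the Taylor coefficients in $\hbar$ of the integral in
\eqref{eq:main}.

\subsection{Separable potentials.}
Call a smooth function on $\Rr$ a {\it well} if it tends to $+\infty$ at
both ends and its only critical point is a nondegenerate minimum. For a
well $V_i$, let $h_i(I)$ be the Hamiltonian $p^2/2+V_i$ as a function of
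its action. Below any fixed energy, down to the bottom of the well, the
eigenvalues of $-\frac12\hbar^2d^2/dx^2+V_i$ are
$h_i(\hbar(j+\frac12))+O(\hbar^2)$, $j\ge0$, with uniform error
\cite{HR,CdV2}.

Fix wells $V_0$ and $V_2$, an energy $E$, and a dense space $X$ of smooth
functions on $\Rr$. Put $V_1=V_0+a$ and $V(x)=V_1(x_1)+V_2(x_2)$. Let
$\Acal\subset X$ be an open set on which $V_1$ is a well, $\min V<E$, and
the closed arc $h_1(I_1)+h_2(I_2)=E$ has nonzero curvature. The curvature
condition holds if both periods have negative derivative with respect to
energy, as they do for potentials near $x^2/2+x^4$.

\begin{thm}\label{thm:schrodinger}
For almost every $a\in\Acal$ and every $\eps>0$, the number of eigenvalues
of $-\frac12\hbar^2\Delta+V$ on $\Rr^2$ not exceeding $E$ is
\[
  \frac1{2\pi\hbar^2}\int_{\Rr^2}(E-V)_+\,dx+O(\hbar^{-1/2-\eps}).
\]
\end{thm}

\begin{proof}
We apply Theorem~\ref{thm:elliptic} to $H=h_1+h_2$ with $\mu=(2,2)$. Let
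$s=V_1-\min V_1$. By the Morse lemma, $s=y^2$ for a coordinate $y$ which
depends smoothly on $a$. A smooth even function of $y$ is a smooth
function of $y^2$. So the push-forward of $dx$ under $s$ is
$A(s)\,ds/\sqrt s$, where $A$ is positive and smooth in $a$ and $s\ge0$.
At energy $\zeta$ above the minimum, the action is
\[
  I_1=\frac{\sqrt2\,\zeta}{\pi}\int_0^1\sqrt{\frac{1-r}r}\,A(\zeta r)\,dr .
\]
Its derivative is positive for $\zeta\ge0$, so $h_1$ is smooth in $a$ and
$I_1\ge0$. The same argument applies to $h_2$.

The variation $\partial_bH$ is the time average of $b$ over the orbit of
energy $\zeta$. For the smooth function $b=s^j/A(s)$,
\[
  \oint b\,dt=\sqrt2\int_0^\zeta\frac{s^j\,ds}{\sqrt{s(\zeta-s)}}
  =C_j\zeta^j,\qquad C_j>0 .
\]
Since $\zeta$ is a coordinate on the closed arc, smooth functions $b$
realise all jets at each of its points. These jets depend continuously on
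$b\in C^\infty(\Rr)$, so they are also realised by elements of $X$.
\end{proof}

\section{Rotationally invariant metrics on $S^2$}\label{sec:rot}

For a surface of revolution, every variation of the metric is even in the
angular momentum. Ampleness therefore fails at the torus of meridians.
This is the reason for the symmetric case in the preceding sections, and
it gives a slightly weaker exponent.

Let $X$ be a dense space of smooth functions on $[-1,1]$. A positive
$a\in X$, regarded as a function of height on the unit sphere, is the
conformal factor of a rotationally invariant metric. Every smooth
rotationally invariant metric on $S^2$ is isometric to one with a smooth
conformal factor of this kind. In Mercator coordinates the metric is
\[
  w(r)(dr^2+d\varphi^2),\qquad w(r)=a(\tanh r)/\cosh^2r .
\]
It is called {\it simple} if the only critical point of $w$ is a
nondegenerate maximum, with value $w_0$. At unit speed and angular
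momentum $x\in[0,\sqrt{w_0}]$, the radial action is
\[
  f(x)=\frac1\pi\int\sqrt{(w(r)-x^2)_+}\,dr .
\]
Let $\Acal$ be the set of $a$ for which the metric is simple and satisfies
the {\it twist condition} $f''\ne0$ on $[0,\sqrt{w_0}]$. Let $N(\lambda)$
be the number of eigenvalues of $-\Delta$ not exceeding $\lambda^2$,
counted with multiplicity.

\begin{thm}\label{thm:rot}
The set $\Acal$ is open and nonempty. For almost every $a\in\Acal$ and
every $\eps>0$,
\[
  N(\lambda)=\frac{\mathrm{Area}}{4\pi}\,\lambda^2+O(\lambda^{5/9+\eps}).
\]
\end{thm}

\begin{proof}
We first determine the form of $f$. As a function of the height
$\zeta=\tanh r$, we have $w=a(\zeta)(1-\zeta^2)$, which has nonzero
derivative at $\zeta=\pm1$. So simplicity is an open condition. As in the
proof of Theorem~\ref{thm:schrodinger}, the push-forward of
$w\,dr=a\,d\zeta$ under $s=w$ is $A(s)\,ds/\sqrt{w_0-s}$, where $A$ is
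positive and smooth in $a$ and $s\in[0,w_0]$. Since $|w'/w|\to2$ at each
pole, $A(0)=\sqrt{w_0}$. Write $A(s)=\sqrt{w_0}+sA_1(s)$. Then
\[
  f(x)=\frac1\pi\int_{x^2}^{w_0}\sqrt{\frac{s-x^2}{w_0-s}}\,
  \frac{A(s)}s\,ds=-x+\Phi(x^2),
\]
where
\[
  \Phi(v)=\sqrt{w_0}+\frac{w_0-v}\pi\int_0^1\sqrt{\frac y{1-y}}\,
  A_1\big(v+y(w_0-v)\big)\,dy .
\]
The function $\Phi$ is smooth in $a$ and $v\in[0,w_0]$, so $\Acal$ is
open. We extend $\Phi$ smoothly beyond this interval, as in
Section~\ref{sec:elliptic}.

For the smooth variation $b=a\,(w_0-w)^j/A(w)$ we have
\begin{equation}\label{eq:abel}
  \partial_b\Phi(v)=\frac1{2\pi}\int_v^{w_0}
  \frac{(w_0-s)^j\,ds}{\sqrt{(s-v)(w_0-s)}}=C_j'(w_0-v)^j,\qquad C_j'>0 .
\end{equation}
By the density of $X$, $\Phi$ is $k$-ample on $[0,w_0]$ for every $k$. For
the round sphere, $A=\Phi=1$. So \eqref{eq:abel} with $j=1$ shows that
$a=1+\epsilon\zeta^2$ satisfies the twist condition for small
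$\epsilon\ne0$. By density again, $\Acal$ is nonempty.

Colin de Verdi\`ere \cite[Section~6]{CdV} (see also \cite{bleher}) proved
that the eigenvalues of a simple surface of revolution, with multiplicity,
are $R_{jl}^2+O(1)$, uniformly in $j\ge0$ and $l\in\Zz$, where
\[
  R_{jl}\,f(|l|/R_{jl})=j+\tfrac12 .
\]
This is the EBK rule with Maslov index $2$ for the radial action and $0$
for the angular momentum. The function $Rf(|l|/R)$ increases with $R$.
Hence, for some constant $C$, $N(\lambda)$ lies between the values at
$R^2=\lambda^2\pm C$ of
\[
  \sum_l\Big\lfloor Rf\Big(\frac{|l|}R\Big)+\frac12\Big\rfloor
  =\sum_lRf\Big(\frac{|l|}R\Big)
  -\sum_l\psi\Big(R\,\Phi\Big(\frac{l^2}{R^2}\Big)+\frac12\Big).
\]
The sums are over $|l|\le R\sqrt{w_0}$, and we have used the periodicity
of $\psi$ to remove the integer $|l|$. By the trapezoidal rule, the first
sum on the right is
\[
  2R^2\int_0^{\sqrt{w_0}}f\,dx+O(1)=\frac{R^2}2\int w\,dr+O(1)
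  =\frac{\mathrm{Area}}{4\pi}R^2+O(1).
\]
By case ii) of Proposition~\ref{prop:saw}, the second is
$O(R^{1/2+1/18+\eps})$ for almost every $a$.
\end{proof}

\section{Discussion}\label{sec:discussion}

For almost every integrable system with a curved energy surface, the
fluctuations of the level counting function are no larger, up to a factor
$\hbar^{-\eps}$, than the contribution of a single periodic torus. In two
freedoms this remains true when the energy curve ends on elliptic
singularities, whose Maslov indices cancel the boundary term.

The results are metric. They say nothing about a prescribed system, and in
particular nothing about the circle problem itself. The exceptional set
may depend on the energy $E$ unless the Hamiltonian is homogeneous. We do
not expect the exponents for finite-dimensional families to be sharp. Nor
have we reached the expected exponent $1/2$ for surfaces of revolution,
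where the loss arises entirely near the meridians. It remains to treat
points of zero curvature, elliptic singularities in more than two
freedoms, and hyperbolic singularities, at which the actions are no longer
smooth.

\begin{thebibliography}{99}

\bibitem{berry}
M.V. Berry. Semiclassical theory of spectral rigidity.
{\em Proc. R. Soc. Lond. A}, 400:229--251, 1985.

\bibitem{BT}
M.V. Berry and M. Tabor. Closed orbits and the regular bound spectrum.
{\em Proc. R. Soc. Lond. A}, 349:101--123, 1976.

\bibitem{bleher}
P.M. Bleher. Distribution of energy levels of a quantum free particle on a
surface of revolution. {\em Duke Math. J.}, 74:45--93, 1994.

\bibitem{BG}
J. Bourgain and L. Guth. Bounds on oscillatory integral operators based on
multilinear estimates. {\em Geom. Funct. Anal.}, 21:1239--1295, 2011.

\bibitem{charbonnel}
A.-M. Charbonnel. Comportement semi-classique du spectre conjoint
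d'op\'erateurs pseudodiff\'erentiels qui commutent.
{\em Asymptotic Anal.}, 1:227--261, 1988.

\bibitem{CdV}
Y. Colin de Verdi\`ere. Spectre conjoint d'op\'erateurs
pseudo-diff\'erentiels qui commutent II. Le cas int\'egrable.
{\em Math. Z.}, 171:51--73, 1980.

\bibitem{CdV2}
Y. Colin de Verdi\`ere. Bohr--Sommerfeld rules to all orders.
{\em Ann. Henri Poincar\'e}, 6:925--936, 2005.

\bibitem{DHV}
M. Dauge, M. Hall, and S. V\~u Ng\d{o}c. Asymptotic lattices, good
labellings, and the rotation number for quantum integrable systems.
arXiv:1904.10668.

\bibitem{FR}
J.A. Foxman and J.M. Robbins. The Maslov index and nondegenerate
singularities of integrable systems. {\em Nonlinearity}, 18:2775--2794,
2005.

\bibitem{GS}
L. Gass and M. Stecconi. The number of critical points of a Gaussian
field: finiteness of moments. {\em Probab. Theory Related Fields}, 2024.

\bibitem{GK}
S.W. Graham and G. Kolesnik. {\em Van der Corput's method of exponential
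sums}. Cambridge University Press, 1991.

\bibitem{hardy}
G.H. Hardy. The average order of the arithmetical functions $P(x)$ and
$\Delta(x)$. {\em Proc. London Math. Soc.}, 15:192--213, 1917.

\bibitem{HR}
B. Helffer and D. Robert. Puits de potentiel g\'en\'eralis\'es et
asymptotique semi-classique. {\em Ann. Inst. H. Poincar\'e Phys.
Th\'eor.}, 41:291--331, 1984.

\bibitem{hlawka}
E. Hlawka. \"Uber Integrale auf konvexen K\"orpern I, II.
{\em Monatsh. Math.}, 54:1--36, 81--99, 1950.

\bibitem{hormander}
L. H\"ormander. {\em The analysis of linear partial differential operators
I}. Springer, 1983.

\bibitem{huxley}
M.N. Huxley. Exponential sums and lattice points III.
{\em Proc. London Math. Soc.}, 87:591--609, 2003.

\bibitem{IKKN}
A. Ivi\'c, E. Kr\"atzel, M. K\"uhleitner, and W.G. Nowak. Lattice points
in large regions and related arithmetic functions: recent developments in
a very classic topic. arXiv:math/0410522.

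\bibitem{IM}
H. Iwaniec and C.J. Mozzochi. On the divisor and circle problems.
{\em J. Number Theory}, 29:60--93, 1988.

\bibitem{jarnik}
V. Jarn\'{\i}k. \"Uber Gitterpunkte in mehrdimensionalen Ellipsoiden.
{\em Math. Ann.}, 100:699--721, 1928.

\bibitem{keller}
J.B. Keller. Corrected Bohr--Sommerfeld quantum conditions for
nonseparable systems. {\em Ann. Phys.}, 4:180--188, 1958.

\bibitem{kendall}
D.G. Kendall. On the number of lattice points inside a random oval.
{\em Quart. J. Math. Oxford}, 19:1--26, 1948.

\bibitem{LY}
X. Li and X. Yang. An improvement on Gauss's circle problem and
Dirichlet's divisor problem. arXiv:2308.14859.

\bibitem{major}
P. Major. Poisson law for the number of lattice points in a random strip
with finite area. {\em Probab. Theory Related Fields}, 92:423--464, 1992.

\bibitem{MM}
C.A. Micchelli and P. Milman. A formula for Kergin interpolation in
$\Rr^k$. {\em J. Approx. Theory}, 29:294--296, 1980.

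\bibitem{PT}
Y.N. Petridis and J.A. Toth. The remainder in Weyl's law for random
two-dimensional flat tori. {\em Geom. Funct. Anal.}, 12:756--775, 2002.

\bibitem{schmidt}
W.M. Schmidt. A metrical theorem in geometry of numbers.
{\em Trans. Amer. Math. Soc.}, 95:516--529, 1960.

\bibitem{seeley}
R.T. Seeley. Extension of $C^\infty$ functions defined in a half space.
{\em Proc. Amer. Math. Soc.}, 15:625--626, 1964.

\bibitem{sinai}
Ya.G. Sinai. Poisson distribution in a geometric problem.
{\em Adv. Soviet Math.}, 3:199--214, 1991.

\end{thebibliography}

\end{document}
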